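\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\prob}{\mathbf P}
\newcommand{\expe}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\title{The critical density and exceptional times for
$1/|x-y|^2$ percolation on $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aizenman and Newman proved that percolation on $\Z$, with $x$ and $y$
joined with probability about $\beta/|x-y|^2$, has an infinite cluster
at its critical point $\beta_c$. They showed that the density $\theta$
of this cluster satisfies $\beta_c\theta^2\ge1$. Renormalization group
calculations predict equality.

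We prove that $\beta_c\theta^2=1$. We then show that the critical
infinite cluster is dynamically sensitive: if the edges are resampled
independently at rate one, then almost surely there is a dense set of
times at which every cluster is finite.
\end{abstract}

\section{Introduction}

We study dynamical long range percolation on $\Z$. Any two integers
form an edge, which is open with a probability that falls off like the
inverse square of its length. The edges forget their states at
independent random times. At a fixed time we see ordinary long range
percolation, and the question is what else can be seen at random times.

To make this precise, fix $\beta>0$ and positive numbers
$J(n)=n^{-2}+O(n^{-3})$. The edge $e=\{u,v\}$ has length $|e|=|u-v|$,
and we put
$$p_e=1-e^{-\beta J(|e|)}.$$
The states of the edges are independent, stationary, right continuous
Markov chains. Each is resampled at rate one, and is then open with
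probability $p_e$. Let $\omega(t)$ be the graph of open edges at time
$t$. Let $\theta(\beta)$ be the probability that the origin is in an
infinite cluster of $\omega(0)$, and let
$\beta_c=\inf\{\beta:\theta(\beta)>0\}$.

Newman and Schulman \cite{NS} proved that $\beta_c<\infty$. Aizenman
and Newman \cite{AN} proved that $\beta\theta(\beta)^2\ge1$ whenever
$\theta(\beta)>0$. Since $\theta$ is right continuous, this gives
\begin{equation}\label{an}
\beta_c\,\theta(\beta_c)^2\ge1,
\end{equation}
so the model percolates at its critical point. See \cite{ACCN} for the
Ising and Potts models and \cite{DGT} for short proofs. The
calculations of Anderson, Yuval and Hamann \cite{AYH} and Cardy
\cite{Cardy} predict a transition of Kosterlitz--Thouless type at which
(\ref{an}) is an equality; see also Imbrie and Newman \cite{IN}. The
best result we know in this direction is that $\beta_c\to1$ as
$J(1)\to\infty$ \cite{NS,IN}. This makes (\ref{an}) sharp in the limit,
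but does not give equality for any fixed $J$.

Dynamical percolation was introduced by H\"aggstr\"om, Peres and Steif
\cite{HPS}. On the triangular and square lattices there is no infinite
cluster at criticality, but one appears at exceptional times
\cite{SS,GPS}. The opposite phenomenon, a critical infinite cluster
that disappears at exceptional times, was found in \cite{HPS} and
studied by Peres, Schramm and Steif \cite{PSS}. Their examples are
specially built graphs and spherically symmetric trees, and \cite{PSS}
also gives examples where the critical cluster never disappears. By the
recent preprint \cite{OA}, no locally finite transitive graph with
$p_c<1$ has a critical infinite cluster at all.

This leaves two problems about the inverse square model. Is (\ref{an})
an equality, and does the critical infinite cluster exist at all times?
We show that the answers are yes and no, for every $J$. To our
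knowledge the second answer gives the first translation invariant
independent percolation model whose infinite cluster disappears at
exceptional times.

Our construction of these times follows an idea of Amir and Hoffman
\cite{AH}, who built on \cite{H} to find times at which a dynamical
random walk on $\Z^2$ visits the neighbours of the origin infinitely
often and the origin finitely often. They group consecutive scales into
super segments, ask for a rare event at one unspecified scale in each,
and bound the correlation of this event at two times. Here the rare
event is a pair of cuts that separates the origin from infinity. In a
super segment of $n$ scales one expects such a pair with probability
about $n\cdot n^{-2}$, and it is forgotten after time $1/n$. These two
effects balance exactly, so we can lose only constant factors.

The proof has two parts. The first (Theorem \ref{second}) is the second
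moment argument. It produces exceptional times if intervals fail to be
crossed often enough, compared with the excess of $\beta\theta^2$ over
$1$ seen at finite scales. The second (Theorem \ref{sum}) shows that at
$\beta_c$ they do fail this often, since otherwise the model would
percolate at a smaller $\beta$. The equality in (\ref{an}) comes out of
the second part.

\section{Definitions, Notation and Main Results}\label{sec:defs}

Except where we say otherwise, $\beta=\beta_c$, $\theta=\theta(\beta_c)$
and $\omega=\omega(0)$. The set of exceptional times is
$$\Exc=\{t\ge0:\ \text{every cluster of $\omega(t)$ is finite}\}.$$
Our main results are the following.

\begin{thm}\label{main}
Almost surely $\Exc$ contains a dense $G_\delta$ subset of $[0,\infty)$.
\end{thm}

\begin{thm}\label{equal}
$\beta_c\,\theta(\beta_c)^2=1$.
\end{thm}

Let $\omega_\ell$ be the graph of open edges of length at most $\ell$.
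An \emph{$\ell$-path} is a self-avoiding path in $\omega_\ell$. A path
\emph{crosses} $[a,b]$ if it joins $(-\infty,a]$ to $[b,\infty)$. An
edge $\{u,v\}$ with $u<v$ \emph{covers} $z$ if $u\le z\le v$, and
\emph{jumps over} $[a,b]$ if $u<a$ and $b<v$. We write
$\omega\setminus e$ for $\omega$ with the edge $e$ closed, and $|I|$
for the number of integers in an interval $I$.

Let $K$ be the cluster of the origin. The two quantities that drive the
proof are
$$X(V)=\beta_c\,\prob(|K|\ge V)^2-1
\qquad\text{and}\qquad
y(s)=\prob(\text{no $s$-path crosses }[-s,s]).$$
The function $X$ is nonincreasing, and it is nonnegative by (\ref{an}).
The event defining $y(s)$ depends only on the edges of $\omega_s$
inside $[-2s,2s]$.

Theorem \ref{main} will be deduced from two estimates.

\begin{thm}\label{second}
There is $s_0$, and for every $A$ there is $c_A>0$, with the following
property. Let $s\ge s_0$ and $n\ge1$ be integers, let $0<T\le1$, and
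suppose that
\begin{equation}\label{hyp}
\sum_r X(r^{1/16})\le A,
\end{equation}
where $r$ runs over the powers of two in $[s,64^ns]$. Then with
probability at least
$$c_A\,T\min(1,n\,y(s))^2$$
there is $t\in[0,T]$ such that no infinite cluster of $\omega(t)$ meets
$[-ns,ns]$.
\end{thm}

\begin{thm}\label{sum}
Let $\Lambda=1000$, $x_i=X(\Lambda^i)$ and $y_i=y(4\Lambda^i)$. There
is $C$ such that for all $N$
$$\sum_{i=0}^N x_i\le C+C\sum_{i=0}^N y_i .$$
\end{thm}

The letters $c$ and $C$ denote positive constants that depend only on
$J$ and may change at each occurrence. Any further dependence is shown
by a subscript.

\section{Proof of Theorem \ref{second}}

We first collect some standard estimates. Then we define the cuts and
bound their probabilities at one time and at two times. The last part
combines these bounds over a super segment. Our cuts are a version of
those used in \cite{AN}, and the two time bound resembles the
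computations for dynamical circle covering in \cite{JS}.

\subsection{Long Range Percolation Lemmas}

We have $c|e|^{-2}\le p_e\le C|e|^{-2}$ and $p_e\le1-c$. Two
consequences will be used repeatedly.
\begin{itemize}
\item[(F1)] Let $S$ be a finite set. The expected number of open edges
longer than $\ell$ with an endpoint in $S$ is at most $C|S|/\ell$. The
probability that there are none is at least $e^{-C|S|/\ell}$. Edges
longer than $\ell$ are independent of $\omega_\ell$.
\item[(F2)] For any event $E$,
$\prob(e\text{ is open},\ \omega\setminus e\in E)\le Cp_e\prob(E)$.
\end{itemize}
We also use the Harris--FKG inequality and the bounded differences
inequality \cite{McD}. The latter concerns a function $Q$ of
independent variables such that the $i$th variable can change $Q$ by at
most $a_i$. With $a^2=\sum a_i^2$, it says that
$$\expe e^{\lambda(Q-\expe Q)}\le e^{\lambda^2a^2/8}
\qquad\text{and}\qquad
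\prob(Q\le\expe Q-u)\le e^{-2u^2/a^2}$$
for all real $\lambda$ and all $u>0$.

\begin{lemma}\label{ylem}
We have $y(s)\ge cs^{-\beta}$, and $y(s)\to0$ as $s\to\infty$. For
$0<\delta<1$,
$$\prob(\text{no $\delta s$-path crosses }[-s,s])\le C_\delta\,y(s).$$
\end{lemma}

\begin{proof}
The probability that no edge of $\omega_s$ covers $0$ is
$\exp(-\beta\sum_{m\le s}(m+1)J(m))\ge cs^{-\beta}$.

Suppose that no $s$-path crosses $[2s,4s]$ or $[-4s,-2s]$, and that no
open edge longer than $s$ has an endpoint in $[-4s,4s]$. By (F1) this
has probability at least $cy(s)^2$, and it implies that no infinite
cluster meets $[-s,s]$. The probability of that event tends to zero,
by ergodicity and $\theta>0$.

The last claim follows from (F1), by closing all edges longer than
$\delta s$ with an endpoint in $[-2s,2s]$.
\end{proof}

\subsection{Estimating $\prob(F_k(z,0))$ and
$\prob(F_k(z,0)\cap F_{k'}(z',t))$}

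Fix $s$ large and write $y=y(s)$. The \emph{scale} of an edge is the
largest power of two not exceeding its length. Let $e$ have scale
$r\ge s$, let $u$ be an endpoint of $e$, and let $S$ be the cluster of
$u$ in $\omega_{r^{1/4}}$.
\begin{itemize}
\item Call $u$ \emph{heavy} if $|S|\ge r^{1/16}$. This is decided by
the edges of $\omega_{r^{1/4}}$ within distance $r^{5/16}$ of $u$.
\item Call $u$ \emph{attached} if it is heavy, or if some open edge
other than $e$ is longer than $r^{1/4}$ and has an endpoint in $S$.
\end{itemize}
The edge $e$ is \emph{strong} if both endpoints are heavy, and
\emph{usable} if both are attached. Both events are increasing and do
not depend on the state of $e$. If $u$ is not attached, then its
cluster in $\omega\setminus e$ is $S$, which lies within distance
$r^{5/16}$ of $u$.

By (F1), the probability that $u$ is attached but not heavy is at most
$Cr^{-3/16}$. So is the probability that $u$ is in an infinite cluster
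but is not heavy. The two endpoints are heavy independently. Using
(\ref{an}) we obtain
\begin{equation}\label{strong}
\beta\,\prob(e\text{ strong})\ge1-Cr^{-3/16},\qquad
\beta\,\prob(e\text{ usable})\le1+X(r^{1/16})+Cr^{-3/16}.
\end{equation}

For $k\ge1$ put $L=8^ks$. A point $z$ is a \emph{$k$-cut} if
\begin{itemize}
\item[(i)] no $s$-path crosses $[z-s,z+s]$,
\item[(ii)] no open edge longer than $s$ has an endpoint in
$[z-s,z+s]$, and
\item[(iii)] no open usable edge of length at most $L$ jumps over
$[z-s,z+s]$.
\end{itemize}
Let $\mathcal Z_k$ be the set of pairs $z=(z_-,z_+)$ of multiples of
$5s$ with $z_-\in[-3L,-2L]$ and $z_+\in[2L,3L]$. Its size is of order
$64^k$. For $z\in\mathcal Z_k$ let $F_k(z,t)$ be the event that, at
time $t$, both $z_-$ and $z_+$ are $k$-cuts and no open edge longer
than $L$ has an endpoint in $[-4L,4L]$.

\begin{lemma}\label{isolate}
On $F_k(z,t)$ no infinite cluster of $\omega(t)$ meets $[-L/2,L/2]$.
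\end{lemma}

\begin{proof}
Suppose an infinite self-avoiding open path starts in $[-L/2,L/2]$.
Follow it until it leaves $[-4L,4L]$, say on the right. The edges used
have length at most $L$. One of them, $e$, jumps over $[z_+-s,z_++s]$.
Otherwise some subpath would cross this interval using only edges with
an endpoint in it, contradicting (i) and (ii).

By (iii) an endpoint $u$ of $e$ is not attached. Its cluster in
$\omega(t)\setminus e$ lies within distance $L^{5/16}$ of $u$, and
$u\ge L$. So this cluster is finite and does not contain the start of
the path. But it must contain either the whole part of the path before
$e$ or the whole part after $e$.
\end{proof}

\begin{lemma}\label{first}
If (\ref{hyp}) holds and $k\le2n$, then
$\prob(F_k(z,0))\ge c_A\,y^2\,64^{-k}$.
\end{lemma}

\begin{proof}
All the conditions defining $F_k(z,0)$ are decreasing, and (iii) is an
intersection of decreasing events, one for each edge. By Harris--FKG
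and (F1),
$$\prob(F_k(z,0))\ge cy^2\prod_e\bigl(1-p_e\prob(e\text{ usable})\bigr)^2,$$
where $e$ runs over the edges of length at most $L$ that jump over
$[-s,s]$. At most $m$ of them have length $m$. By (\ref{strong}), those
of scale $r$ contribute at most $\ln2+CX(r^{1/16})+Cr^{-3/16}$ to
$\sum_ep_e\prob(e\text{ usable})$. This sum is therefore at most
$\ln(L/s)+CA+C$. Since $\sum_ep_e^2\le C$, the lemma follows.
\end{proof}

The next lemma is the correlation bound.

\begin{lemma}\label{pair}
Let $z\in\mathcal Z_k$, $z'\in\mathcal Z_{k'}$, $t>0$ and
$\tau=1-e^{-t}$. Then
$$\prob(F_k(z,0)\cap F_{k'}(z',t))\le
\begin{cases}
Cy^4\,64^{-k-k'}&\text{if }k\ne k',\\
Cg(|z_--z'_-|)\,g(|z_+-z'_+|)&\text{if }k=k',
\end{cases}$$
where $g(0)=y\,8^{-k(1+\tau)}$ and
$g(D)=y^2\,8^{-k}(s/D)(D/L)^\tau$ for $D>0$.
\end{lemma}

\begin{proof}
For a point $u$ and a power of two $r\ge4s$, let the \emph{block}
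$\cB(u,r)$ be the set of edges of scale $r$ that jump over $[u-s,u+s]$.
At a given time let
$$Q(u,r)=\sum_{e\in\cB(u,r)}p_e\one\{e\text{ is strong}\}.$$
There are $m-2s-1$ jumping edges of length $m$, so (\ref{strong}) gives
$\expe Q(u,r)\ge\ln2-Cs/r-Cr^{-3/16}$. Group the edges of length at
most $r^{1/4}$ according to the interval of length $r^{5/16}$ that
contains their left endpoint. Only $Cr^{11/16}$ groups affect $Q(u,r)$,
each by at most $Cr^{-11/16}$. Call the block \emph{low} if
$Q(u,r)<\expe Q(u,r)-r^{-3/16}$. By the bounded differences inequality,
\begin{equation}\label{low}
\prob(\cB(u,r)\text{ is low})\le\exp(-cr^{5/16}).
\end{equation}

We \emph{test} the blocks $\cB(z_\pm,r)$ with $4s\le r\le8^ks/2$ at
time $0$, and the blocks $\cB(z'_\pm,r)$ with $4s\le r\le8^{k'}s/2$ at
time $t$. If $k=k'$, give $\cB(z'_\pm,r)$ the weight $\tau$ when
$r\ge|z_\pm-z'_\pm|/2$. Give every other tested block the weight $1$.
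The blocks belonging to a $k$-cut lie in $[L,4L]$ or in $[-4L,-L]$. It
follows that two tested blocks can share an edge only if they are
tested at different times and the one tested at time $t$ has weight
$\tau$.

Take any subfamily of the tested blocks. Let $Q^*$ be the weighted sum
of their variables $Q$, each taken at its testing time. Let $N$ be the
event that no edge in one of these blocks is open and strong when that
block is tested. We claim that
\begin{equation}\label{mart}
\expe\bigl[\one_H\one_N\,e^{Q^*}\bigr]\le\prob(H)
\end{equation}
for every event $H$ determined by the states, at the two times, of
edges shorter than all the edges in the subfamily. Indeed, whether $e$
is strong depends only on shorter edges. An edge is closed at one given
time with probability at most $e^{-p_e}$, and at both times with
probability $(1-p_e)(1-\tau p_e)\le e^{-p_e-\tau p_e}$. So (\ref{mart})
follows by integrating out the edges in decreasing order of length.

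Strong edges are usable, so $F_k(z,0)\cap F_{k'}(z',t)$ implies $N$.
Let $w$ be the total weight of all tested blocks, and let $j$ be the
number of distinct points among $z_\pm,z'_\pm$. If no tested block is
low, then $Q^*\ge w\ln2-C$ for the full family. Take $H$ to be the
event that (i) holds at each of the $j$ points, at one of its testing
times. Then $\prob(H)=y^j$, and (\ref{mart}) bounds the probability of
this case by $Cy^j2^{-w}$.

Otherwise let $r$ be the largest scale of a low tested block. Use only
the blocks of larger scale. They have total weight at least
$w-4\log_2r$. Take $H$ to be the event that some tested block of scale
$r$ is low. By (\ref{low}), (\ref{mart}) and Lemma \ref{ylem}, these
cases contribute at most
$$C2^{-w}\sum_{r\ge4s}r^4\exp(-cr^{5/16})\le C2^{-w}s^{-4\beta}
\le Cy^j2^{-w}.$$

It remains to compute $w$. If $k\ne k'$, then $j=4$ and
$w=6k+6k'+O(1)$. If $k=k'$, the side $\pm$ contributes
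$$\log_2(L/s)+\log_2(D/s)+\tau\log_2(L/D)+O(1),\qquad
D=\max(s,|z_\pm-z'_\pm|).$$
This gives the stated bounds.
\end{proof}

\subsection{Proof of Theorem \ref{second}}

\begin{proof}[Proof of Theorem \ref{second}]
We allow the pair of cuts to occur at any scale of the super segment
$n\le k<2n$. Put
$$Z=\sum_{k=n}^{2n-1}\ \sum_{z\in\mathcal Z_k}\int_0^T\one_{F_k(z,t)}\,dt.$$
By Lemma \ref{isolate} it is enough to bound $\prob(Z>0)$ from below.
Lemma \ref{first} gives $\expe Z\ge c_AnTy^2$.

For $n\le k<2n$ and $0<t\le1$ we have $\tau\ge t/2$. The sum of
$g(|z_+-z'_+|)$ over all $z_+$ and $z'_+$ is therefore at most
$$Cy^2\sum_{m=1}^{8^k}\frac1m\Bigl(\frac m{8^k}\Bigr)^\tau+Cy8^{-k\tau}
\le Cy^2\min(n,1/t)+Cye^{-nt/2}.$$
The same holds on the left side. By stationarity and Lemma \ref{pair},
\begin{align*}
\expe Z^2&\le Cn^2T^2y^4
 +CnT\int_0^1\bigl(y^4\min(n,1/t)^2+y^2e^{-nt}\bigr)\,dt\\
&\le CT(n^2y^4+y^2).
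\end{align*}
Hence $\prob(Z>0)\ge(\expe Z)^2/\expe Z^2\ge c_AT\min(1,ny)^2$.
\end{proof}

\section{Proof of Theorems \ref{equal} and \ref{sum}}

This section concerns a single time. We first show that the infinite
cluster is visible locally, inside a large interval. Next we bound the
probability that this local picture fails in terms of $y$. We then
prove a finite size criterion for percolation, and finally we apply it
at $\beta_c$.

\subsection{Counting the Pieces of an Interval}

Let $W$ be a finite interval. A \emph{piece} of $W$ is a cluster of the
graph of open edges with both endpoints in $W$. A \emph{$V$-piece} is a
piece with at least $V$ vertices.

The first lemma is a finite volume form of Hutchcroft's two-ghost
inequality \cite{Hu}, which comes from the method of Aizenman, Kesten
and Newman \cite{AKN}. We include the short proof.

\begin{lemma}\label{ghost}
For all $r\ge1$ and $V>0$,
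$$\sum_{u,v\in W,\ |u-v|\le r}
\prob(u\text{ and }v\text{ lie in different $V$-pieces})
\le C|W|\,r\sqrt{r/V}.$$
\end{lemma}

\begin{proof}
Let $\phi(m)=\min(m/V,1)$. For a piece $P$, let $H(P)$ be the sum of
$1-\one\{e\text{ open}\}/p_e$ over the edges $e\subset W$ of length at
most $r$ with an endpoint in $P$. Expand $\expe\sum_P\phi(|P|)H(P)$ as
a sum over edges, and condition on $\omega\setminus e$ in the term of
$e$. That term is zero if the endpoints of $e$ lie in the same piece of
$\omega\setminus e$. If they lie in different pieces, of sizes $a$ and
$b$, it equals
$$(1-p_e)\bigl(\phi(a)+\phi(b)-\phi(a+b)\bigr).$$
This is nonnegative, and it equals $1-p_e$ when $a,b\ge V$. So the sum
in the lemma is at most
$$2\,\expe\sum_P\phi(|P|)H(P)
=2\sum_{u\in W}\expe\frac{H(P_u)}{\max(V,|P_u|)},$$
where $P_u$ is the piece of $u$.

Explore $P_u$ one vertex at a time, revealing at each step the
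unrevealed edges of $W$ at that vertex. The partial sums of $H(P_u)$
form a martingale whose increments have variance at most $Cr^3$, and
it stops after $|P_u|$ steps. By Doob's inequality, the expected
maximum of its absolute value over the first $2^iV$ steps is at most
$C(r^32^iV)^{1/2}$. Dividing by $2^{i-1}V$ and summing over $i\ge0$
bounds each term by $Cr^{3/2}V^{-1/2}$.
\end{proof}

The following definitions have three parameters: a power of two $M$, a
length $\ell\in[M,|W|]$ and a volume $V_0\ge1$. Let $\cD$ be the set of
powers of two in $[M,2\ell)$. For an edge with $|e|\le\ell$, let $r_e$
be the least element of $\cD$ that is at least $|e|$.

Call $z\in W$ \emph{surrounded} if, for every $r\in\cD$, at least
$\theta r/2$ vertices of $(z-r,z]$ lie in $V_0$-pieces. In that case
let $w_r(z)$ be one of these vertices, chosen uniformly and
independently for each $r$. For $1\le V\le V_0$ define two counts.
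\begin{itemize}
\item $R_{r,V}(z)$ is the number of open edges $e$ that cover $z$, have
$r_e=r$, and lie in a $V$-piece not containing $w_r(z)$.
\item $N_V(z)$ is the number of $V$-pieces containing an edge of
$\omega_\ell$ that covers $z$.
\end{itemize}

\begin{lemma}\label{strands}
With both sums taken over the surrounded points $z$,
$$\expe\sum_zR_{r,V}(z)\le C_M|W|\sqrt{r/V},\qquad
\expe\sum_z(N_V(z)-1)^+\le C_M|W|\sqrt{\ell/V}.$$
\end{lemma}

\begin{proof}
Given $\omega$, the vertex $w_r(z)$ takes any one value with
probability at most $C/r$. An edge with $r_e=r$ covers at most $2r$
points. So the first expectation is at most
$$C\sum_{e:\,r_e=r}\ \sum_w
\prob(e\text{ is open, and $e$ and $w$ lie in different $V$-pieces}),$$
where $w$ is within distance $2r$ of both endpoints of $e$. If we close
$e$, the piece of $w$ is unchanged and some endpoint $u$ of $e$ lies in
a different $V/2$-piece. For each $u$, the sum of $p_e$ over the edges
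at $u$ with $r_e=r$ is at most $C_M/r$. Now (F2) and Lemma \ref{ghost}
give the first bound.

A piece counted by $N_V(z)$ either contains some $w_r(z)$, or contains
an edge counted by some $R_{r,V}(z)$. Hence
$$N_V(z)-1\le\sum_{r\in\cD}R_{r,V}(z)+\sum_{r,2r\in\cD}
\one\{w_r(z),w_{2r}(z)\text{ lie in different pieces}\}.$$
A given pair of vertices equals $(w_r(z),w_{2r}(z))$ with conditional
probability at most $C/r^2$, and this is possible for at most $2r$
points $z$. By Lemma \ref{ghost}, the $r$th term of the last sum
contributes at most $C|W|\sqrt{r/V}$. Summing over $r\in\cD$ gives the
second bound.
\end{proof}

Let $I\subset W$ be an interval with $|I|\ge|W|/100$. Call $I$
surrounded if at least a tenth of its points are. Among the pieces that
contain an $\ell$-path crossing $I$, let $n_V(I)$ be the number of
$V$-pieces, and let $Y_V(I)$ be the total size of those with fewer than
$V$ vertices.

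\begin{cor}\label{mass}
\begin{align}
\expe\bigl[(n_V(I)-1)^+;\ I\text{ surrounded}\bigr]
&\le C_M\sqrt{\ell/V}&&\text{for }1\le V\le V_0,\label{nV}\\
\expe\bigl[Y_V(I);\ I\text{ surrounded}\bigr]
&\le C_M\sqrt{|W|V}&&\text{for }1\le V\le100V_0.\label{YV}
\end{align}
\end{cor}

\begin{proof}
We have $n_V(I)\le N_V(z)$ for every $z\in I$. Averaging over the
surrounded points of $I$ gives (\ref{nV}). In particular
$\expe[n_V(I);\,I\text{ surrounded}]\le C_M\sqrt{|W|/V}$ for
$V\le V_0$. Now (\ref{YV}) follows from
\[
Y_V(I)\le Vn_{V_0}(I)\one\{V>V_0\}
+\sum_{1\le2^i<\min(V,V_0)}2^{i+1}n_{2^i}(I).\qedhere
\]
\end{proof}

To use this we need many surrounded points. Call $u$
\emph{$(R,V)$-rich} if its piece in $[u-R,u+R]$ has at least $V$
vertices. Call $u$ \emph{$(R,V)$-poor} if it is in an infinite cluster
but is not $(R,V)$-rich, and let $f(R,V)$ be the probability of this.

Let $\eta_M$ be the probability that, for some integer $r\ge M$, fewer
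than $3\theta r/4$ vertices of $(-r,0]$ are in infinite clusters. By
the ergodic theorem $\eta_M\to0$ as $M\to\infty$. By the maximal
ergodic inequality, the probability that for some $r$ more than
$\theta r/4$ vertices of $(-r,0]$ are poor is at most $4f(R,V)/\theta$.
So the condition
\begin{equation}\label{rich}
\text{for all $r\in\cD$, at least $\theta r/2$ vertices of $(z-r,z]$
are $(R,V_0)$-rich}
\end{equation}
fails with probability at most $\eta_M+4f(R,V_0)/\theta$. It depends
only on the edges within distance $2\ell+R$ of $z$. If these all lie in
$W$, it implies that $z$ is surrounded.

\begin{lemma}\label{local}
For every $\eps>0$ there is $\delta_0>0$ such that $f(R,V)\le\eps$
whenever $V\le\delta_0R$.
\end{lemma}

\begin{proof}
We may assume $\eps\le\theta^2/400$. Fix $M$ with $\eta_M\le\eps$. We
show by induction that, for a large integer $B\ge M$, we have
$f(BV,V)\le\eps$ for all $V=100^i$. The lemma then follows by
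monotonicity, with $\delta_0=1/(100B)$. The case $V=1$ is trivial.

Suppose $f(BV_0,V_0)\le\eps$. Put
$$V=100V_0,\qquad s=BV,\qquad \ell=R=s/100,\qquad W=[-s/2,s/2],$$
and let $I_+=[s/8,3s/8]$ and $I_-=-I_+$. If $I_+$ is not surrounded,
then (\ref{rich}) fails for at least half of the points in its first
quarter, and for at least half of the points in its last quarter. These
two events are independent. By Markov's inequality,
$$\prob(I_+\text{ is not surrounded})\le(2\eta_M+8\eps/\theta)^2
\le100\eps^2/\theta^2\le\eps/4.$$
The same holds for $I_-$.

Let $u\in[-s/8,s/8]$ be $(s,V)$-poor. Its piece in $W$ has fewer than
$V$ vertices. Follow an infinite self-avoiding open path from $u$ until
it leaves $(-3s/8,3s/8)$. We see that this piece either contains an
$\ell$-path crossing $I_+$ or $I_-$, or contains an endpoint of an open
edge longer than $\ell$. By (F1), the expected number of open edges
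longer than $\ell$ with an endpoint in $W$ is at most $C$. Averaging
over $u$ and using (\ref{YV}), we get
$$f(s,V)\le\frac{C_M\sqrt{sV}+CV}{s}+\frac\eps2
\le\frac{C_M}{\sqrt B}+\frac\eps2 .$$
Since $C_M$ does not depend on $B$ or $V$, this is at most $\eps$ if
$B$ was chosen large enough.
\end{proof}

We can now show that a crossing by short edges is essentially unique.

\begin{lemma}\label{unique}
Let $\eps>0$. If $\delta>0$ is small enough, then the following holds
for all large $L$ and every interval $I\subset[-3L,3L]$ of length
$L/2$. The probability that two different pieces of $W=[-5L,5L]$
contain $\delta L$-paths crossing $I$ is at most $\eps$.
\end{lemma}

\begin{proof}
Let $\ell=\delta L$ with $\delta\le1/100$, and let $V_0$ be a power of
two in $[\delta_1L/2,\delta_1L]$. Let $G$ be the event that the first
third $I_1$ and the last third $I_3$ of $I$ are both surrounded. Apply
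(\ref{rich}) with $R=L$, together with Lemma \ref{local} and Markov's
inequality. This lets us fix $M$ so that $\prob(G^c)\le\eps/3$ for all
small $\delta_1$. By (\ref{nV}),
\begin{equation}\label{big}
\prob(G,\ n_{V_0}(I_3)\ge2)\le C_M\sqrt{\delta/\delta_1}.
\end{equation}

It remains to rule out small pieces. Let $V<V_0$ be a power of two. Let
$T_V$ be the number of pieces with size in $[V,2V)$ that contain an
$\ell$-path crossing $I$, and fix one such path in each, oriented from
left to right. Suppose $G$ holds. For each of these paths and each
surrounded $z\in I_3$, let $e$ be the first edge of the path that
reaches $[z,\infty)$. This gives at least $cLT_V$ pairs $(z,e)$. We
bound the expected number of pairs with $r_e=r$ in two ways.

First, $w_r(z)$ lies in a $V_0$-piece and $e$ does not, so $e$ is
counted by $R_{r,V}(z)$. Lemma \ref{strands} gives the bound
$C_ML\sqrt{r/V}$.

Second, close $e$. The $V_0$-pieces are unchanged, so $G$ still holds.
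The part of the path before $e$ crosses $I_1$, so the left endpoint of
$e$ is now counted by $Y_{2V}(I_1)$. The edge $e$ covers at most $2r$
points, and the sum of $p_e$ over the edges at a given vertex with
$r_e=r$ is at most $C_M/r$. So (F2) and (\ref{YV}) give the bound
$C_M\sqrt{LV}$.

Therefore
$$\expe[T_V;G]\le C_M\sum_{r\in\cD}\min\bigl(\sqrt{r/V},\sqrt{V/L}\bigr)
\le C_M\sqrt{V/L}\,\bigl(1+\ln(L/V)\bigr).$$
The sum over $V<V_0$ is at most $C_M\delta_1^{1/3}$. Choose $\delta_1$
to make this at most $\eps/3$, and then choose $\delta$ to do the same
for (\ref{big}).
\end{proof}

\subsection{Estimating $d(L)$}

Let $0<\delta\le1/100$ and let $L$ be a positive integer. A vertex is
\emph{$L$-long} if a $\delta L$-path joins it to a vertex at distance
at least $L$. A point $z$ is \emph{$L$-good} if $[z-L,z+L]$ contains an
$L$-long vertex, and all $L$-long vertices of $[z-2L,z+2L]$ lie in one
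piece of $[z-5L,z+5L]$. This depends only on the edges inside
$[z-5L,z+5L]$. Put
\begin{gather*}
\rho(L)=\prob(0\text{ is $L$-long}),\qquad
d(L)=\prob(0\text{ is not $L$-good}),\\
h(L)=L^{-1}\expe\bigl[|K|;\ |K|\le2L\bigr].
\end{gather*}
Summing a geometric series inside the expectation gives
\begin{equation}\label{hsum}
\sum_{i\ge0}h(\Lambda^i)<\infty .
\end{equation}
Let $K'$ be the cluster of the origin in $\omega_{\delta L}$. Given
$K'$ with $|K'|\le2L$, (F1) shows that $K=K'$ with probability at least
$c_\delta$. Hence
\begin{equation}\label{htrunc}
\expe\bigl[|K'|;\ |K'|\le2L\bigr]\le C_\delta L\,h(L).
\end{equation}
If $|K|\ge2L$ and $0$ is not $L$-long, then $|K'|<2L$ and an open edge
longer than $\delta L$ has an endpoint in $K'$. By (F1) and
(\ref{htrunc}),
\begin{equation}\label{rho}
\rho(L)\ge\prob(|K|\ge2L)-C_\delta h(L).
\end{equation}

We will use the following \emph{chaining} property. If all multiples of
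$L$ in $[a,b]$ are $L$-good, where $a,b\in L\Z$, then all $L$-long
vertices of $[a-2L,b+2L]$ lie in one piece of $[a-5L,b+5L]$. This holds
because the definitions at two consecutive multiples involve a common
$L$-long vertex.

\begin{lemma}\label{recur}
There is $C_1$, not depending on $\delta$, such that for all $L$
$$d(\Lambda L)\le C_1d(L)^2+C_\delta\bigl(h(L)+y(4\Lambda L)\bigr).$$
\end{lemma}

\begin{proof}
Write $L'=\Lambda L$ and consider three events.
\begin{itemize}
\item[$E_1$:] Two multiples of $L$ in $[-4L',4L']$, more than $10L$
apart, both fail to be $L$-good.
\item[$E_2$:] Some vertex of $[-4L',4L']$ is not $L$-long, and two open
edges longer than $\delta L$ have an endpoint in its cluster in
$\omega_{\delta L}$.
\item[$E_3$:] No $\delta L'$-path crosses $[-4L',4L']$.
\end{itemize}
By independence $\prob(E_1)\le C_1d(L)^2$, and by Lemma \ref{ylem}
$\prob(E_3)\le C_\delta y(4L')$. A cluster $S$ as in $E_2$ lies in
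$[-5L',5L']$ and has at most $2L$ vertices. Given $\omega_{\delta L}$,
it meets two such edges with probability at most $(C|S|/\delta L)^2$.
Summing over $S$ and using (\ref{htrunc}) gives
$\prob(E_2)\le C_\delta h(L)$. We assume that none of the three events
occurs, and show that $0$ is $L'$-good.

Every $\delta L'$-path that crosses an interval $I\subset[-4L',4L']$ of
length $L'/5$ has an $L$-long vertex in $I$. Otherwise it has a subpath
inside $I$, of diameter at least $L'/5-2\delta L'$, with no $L$-long
vertex. Since $E_2$ fails, this subpath has at most one edge longer
than $\delta L$. Its diameter is then at most $2L+\delta L'$, a
contradiction.

Since $E_1$ fails, chaining gives an interval $U$ of length $12L$ with
the following property. The $L$-long vertices of $[-4L',4L']$ to the
left of $U$ lie in one piece $P_-$ of $[-5L',5L']$, and those to the
right lie in one piece $P_+$.

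Let $u\in[-2L',2L']$ be $L'$-long. A $\delta L'$-path from $u$, stopped
at distance $L'$, crosses a subinterval of $[-3L',3L']$ that has length
$L'/5$ and misses $U$. So $u$ is in $P_-$ or $P_+$. If $U$ misses
$[-3L',3L']$, then all such $u$ are in the same one of these. If not,
take a $\delta L'$-path inside $[-5L',5L']$ that crosses $[-4L',4L']$.
It meets both $P_-$ and $P_+$, so $P_-=P_+$. In either case such a path
also provides an $L'$-long vertex in $[-L',L']$.
\end{proof}

\begin{cor}\label{contract}
We can fix $\delta$ so that, for all large $i$,
\begin{equation}\label{half}
d(\Lambda^{i+1})\le\tfrac12d(\Lambda^i)
+C\bigl(h(\Lambda^i)+y_{i+1}\bigr).
\end{equation}
In particular $d(\Lambda^i)\to0$.
\end{cor}

\begin{proof}
For each $L$-long vertex of $[-2L,2L]$, its piece in $[-5L,5L]$
contains a $\delta L$-path crossing one of the twelve intervals
$[jL/2,(j+1)L/2]$, $-6\le j\le5$. By Lemma \ref{ylem}, with probability
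tending to one a single $\delta L$-path in $[-5L,5L]$ crosses all
twelve. This path has an $L$-long vertex in $[-L,L]$. So Lemma
\ref{unique} gives $\limsup_Ld(L)\le12\eps$ when $\delta$ is small.
Take $\eps=1/(48C_1)$ and apply Lemma \ref{recur}. The last claim
follows from (\ref{half}), (\ref{hsum}) and Lemma \ref{ylem}.
\end{proof}

\subsection{A Finite Size Criterion}

In this subsection $\beta$ is any number in $[\beta_c/2,\beta_c]$, and
the constants are uniform in $\beta$ and $L$. Multiscale proofs of
percolation for this model appear in \cite{NS,IN,DGT}, and the
separation of isolated faults from colliding ones is familiar from work
of G\'acs \cite{Gacs}. What we need in addition is that the condition
on $d(L)$ be linear in $\beta\rho(L)^2-1$, as the flow of \cite{AYH}
suggests. For this we follow an isolated fault through many scales at
once, and pay a constant factor only at a collision.

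\begin{lemma}\label{crit}
There is $\eps_0>0$ with the following property. If for some $L$ and
some $x\in(0,1]$ we have $\beta\rho(L)^2\ge1+x$ and
$d(L)\le\eps_0x$, then $\theta(\beta)>0$.
\end{lemma}

\begin{proof}
Put $L_l=\Lambda^lL$, and call the multiples of $L_l$ the
\emph{$l$-sites}. We make three definitions by induction on $l\ge0$.
\begin{itemize}
\item A vertex is \emph{$l$-live} if it is $L$-long and, for every
$k<l$, is at distance more than $50L_k$ from every $k$-collision.
\item An $l$-site $z$ is \emph{good} if $[z-L_l,z+L_l]$ contains an
$l$-live vertex, and all $l$-live vertices of $[z-2L_l,z+2L_l]$ lie in
one piece of $[z-5L_l,z+5L_l]$. Otherwise it is \emph{bad}.
\item A \emph{$0$-collision} is a bad $0$-site. For $l\ge1$, an
$l$-site $z$ is an \emph{$l$-collision} if $[z-30L_l,z+30L_l]$ contains
two bad $(l-1)$-sites more than $10L_{l-1}$ apart, or two
$(l-1)$-collisions more than $100L_{l-1}$ apart.
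\end{itemize}
By induction, these three properties depend only on the edges within
distance $2L_l$, $5L_l$ and $35L_l$ respectively. An $(l+1)$-live
vertex is $l$-live, and chaining holds for good $l$-sites and $l$-live
vertices. Let $b_l$ and $q_l$ be the probabilities that an $l$-site is
bad and that it is a collision. Then $b_0=q_0=d(L)$, and by
independence
\begin{equation}\label{q}
q_l\le C(b_{l-1}^2+q_{l-1}^2).
\end{equation}

We note that an $l$-site $z$ with no $l$-live vertex in
$[z-L_l,z+L_l]$ is a collision. This is clear for $l=0$. For $l\ge1$,
let $z'=z\pm L_l/2$. If no $(l-1)$-live vertex is within $L_{l-1}$ of
$z'$, then $z'$ is an $(l-1)$-collision by induction. If there is such
a vertex, it is not $l$-live, so there is an $(l-1)$-collision within
$51L_{l-1}$ of $z'$. The two choices of $z'$ show that $z$ is a
collision.

\medskip
\emph{Tracing a bad site back to a collision.} Let $z_m$ be a bad
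$m$-site. If a bad $l$-site $z_l$ is not a collision, then $l\ge1$, and
by the last remark and chaining there is a bad $(l-1)$-site $z_{l-1}$
within $2L_l$ of $z_l$. Repeating this, we get bad sites
$z_m,\dots,z_k$, of which only $z=z_k$ is a collision. They satisfy
$|z-z_l|\le3L_l$.

Suppose $k<m$, and let $k\le l<m$. Since $z_{l+1}$ is not a collision,
all bad $l$-sites within $30L_{l+1}$ of it are within $10L_l$ of $z_l$.
So every $l$-site $z'$ with $13L_l<|z'-z|\le26L_{l+1}$ is good. By
chaining, the $l$-live vertices of
$$[z+19L_l,\ z+22L_{l+1}]\cap(-\infty,z_m+4L_m]$$
lie in one piece of $W=[z_m-5L_m,z_m+5L_m]$. This piece does not depend
on $l$. Indeed, if $l+1<m$, a good $(l+1)$-site in
$[z+20L_{l+1},z+21L_{l+1}]$ provides a vertex that belongs to the sets
for both $l$ and $l+1$. Call the piece $P_+$, and define $P_-$ in the
same way to the left of $z$.

No $m$-live vertex is within $50L_k$ of $z$. So all $m$-live vertices
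of $[z_m-2L_m,z_m+2L_m]$ lie in $P_-\cup P_+$. As $z_m$ is bad and is
not a collision, we conclude that $P_-\ne P_+$.

For integers $a\in(100L_k,L_m]$, define $l(a)$ by
$20L_{l(a)}<a\le20L_{l(a)+1}$. Let $\nu_a^\pm$ be the indicator that
$z\pm a$ is $l(a)$-live. If $\nu_a^\pm=1$ then $z\pm a\in P_\pm$. So
the edge $\{z-a,z+a'\}$ is closed whenever $\nu_a^-\nu_{a'}^+=1$.

Now regard $k$ and $z$ as fixed. The variable $\nu_a^\pm$ depends only
on the edges within distance $a/10$ of $z\pm a$. So the variables
$\nu$, the event that $z$ is a $k$-collision, and the edges
$\{z-a,z+a'\}$ are independent. A union bound over $k$ and $z$ gives
\begin{equation}\label{union}
b_m\le7\sum_{k=0}^m\Lambda^{m-k}q_k\,
\expe\exp\Bigl(-\beta\sum_{a,a'}J(a+a')\nu_a^-\nu_{a'}^+\Bigr),
\end{equation}
where the inner sum is empty if $k=m$.

\medskip
\emph{Estimating the expectation.} Let $\lambda_a^\pm$ be the indicator
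that $z\pm a$ is $L$-long, and put
$$Q=\sum_{a,a'}J(a+a')\lambda_a^-\lambda_{a'}^+,\qquad
D_l=\sum_{\pm}\sum_{a:\,l(a)=l}\frac{\lambda_a^\pm-\nu_a^\pm}{a}.$$
Since $\sum_{a'}J(a+a')\le C/a$, the inner sum in (\ref{union}) is at
least $Q-C\sum_{l=k}^{m-1}D_l$. Comparison with an integral gives
$$\expe Q\ge\rho(L)^2(m-k)\ln\Lambda-C.$$
Group the edges of length at most $\delta L$ according to the interval
of length $L$ that contains their left endpoint. A group at distance
about $jL$ from $z$ changes $Q$ by at most $C/j$. The bounded
differences inequality therefore gives
$\expe e^{2\beta(\expe Q-Q)}\le C$.

Next, $0\le D_l\le C$ and $\expe D_l\le C\sigma_m$, where
$\sigma_m=\sum_{j<m}q_j$. The $D_l$ with even $l$ are independent, and
so are those with odd $l$. For any constant $C'$ we have
$e^{C'D_l}\le1+C_{C'}D_l$, and so by Cauchy--Schwarz
$$\expe\exp\Bigl(C'\sum_lD_l\Bigr)\le\exp\bigl(C_{C'}\sigma_m(m-k)\bigr).$$
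One more use of Cauchy--Schwarz, and $\beta\rho(L)^2\ge1+x$, turn
(\ref{union}) into
\begin{equation}\label{flow}
b_m\le C_2\sum_{k=0}^mq_k\,\Lambda^{-(m-k)(x-C_2\sigma_m)}
\end{equation}
for some constant $C_2\ge1$.

\medskip
\emph{Solving the recursion.} We claim that
$b_m,q_m\le2C_2b_0\Lambda^{-mx/3}$ for all $m$, if $\eps_0$ is small
enough. Suppose this holds for all indices below $m$. By (\ref{q}),
$q_k\le Cb_0^2\Lambda^{-2kx/3}$ for $1\le k\le m$. Hence
$$\sum_{k=0}^mq_k\Lambda^{kx/3}\le b_0+Cb_0^2/x
\le(1+C\eps_0)b_0\le2b_0.$$
This gives the claim for $q_m$. It also gives
$C_2\sigma_m\le2C_2\eps_0x\le2x/3$, and then (\ref{flow}) gives the
claim for $b_m$.

By the Borel--Cantelli lemma, almost surely for all large $m$ the
$m$-sites $0$ and $2L_m$ are good, and no $m$-collision is within
$53L_m$ of the origin. For such $m$, the $m$-live vertices of
$[-L_m,3L_m]$ are $(m+1)$-live. They include one in $[-L_m,L_m]$ and
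one in $[L_m,3L_m]$. Since the $(m+1)$-site $0$ is good, they are
joined to all $(m+1)$-live vertices of $[-L_{m+1},L_{m+1}]$. So for all
large $m$ these vertices lie in the same cluster, which is infinite.
\end{proof}

\subsection{Proof of Theorems \ref{equal} and \ref{sum}}

\begin{proof}[Proof of Theorems \ref{equal} and \ref{sum}]
Fix $\delta$ as in Corollary \ref{contract}. For each $L$, both
$\rho(L)$ and $d(L)$ depend on finitely many edges, so they are
continuous in $\beta$. At $\beta_c$ we must therefore have
$$d(L)\ge\eps_0\min\bigl(1,\beta_c\rho(L)^2-1\bigr).$$
Otherwise Lemma \ref{crit} would apply at some $\beta<\beta_c$. Since
$d(\Lambda^i)\to0$, this and (\ref{rho}) give, for all large $i$,
\begin{equation}\label{xd}
x_{i+1}\le X(2\Lambda^i)\le C\bigl(d(\Lambda^i)+h(\Lambda^i)\bigr).
\end{equation}
The right side tends to zero, and $x_i\to\beta_c\theta^2-1$. Together
with (\ref{an}) this proves Theorem \ref{equal}.

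Summing (\ref{half}) and using (\ref{hsum}), we get
$\sum_{i\le N}d(\Lambda^i)\le C+C\sum_{i\le N}y_i$. Summing (\ref{xd})
now proves Theorem \ref{sum}.
\end{proof}

\section{Proof of Theorem \ref{main}}

What remains is to choose super segments to which Theorem \ref{second}
applies, and then to use ergodicity and Baire's theorem.

\begin{proof}[Proof of Theorem \ref{main}]
We claim that there are $A$, $c>0$ and pairs $(s,n)$ with $s\ge s_0$
and $ns$ arbitrarily large, such that (\ref{hyp}) holds and
$ny(s)\ge c$.

Suppose first that $\sum_ix_i<\infty$. Since $X$ is monotone, the sum
in (\ref{hyp}) converges even when taken over all powers of two. We may
then take $s=s_0$ and any large $n$.

Suppose instead that $\sum_ix_i=\infty$, so that every $x_i$ is
positive. Write $x'_i=x_{\lfloor i/16\rfloor}$. Then
$\sum_{i\le N}x'_i\le16\sum_{i\le N}x_i$, so Theorem \ref{sum} rules
out $y_i=o(x'_i)$. Thus $y_i\ge cx'_i$ for infinitely many $i$. For
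these $i$ take
$$s=4\Lambda^i,\qquad n=\lceil1/x'_i\rceil.$$
Then $ny(s)\ge c$. The sum in (\ref{hyp}) has at most $7n$ terms, each
at most $x'_i$, so it is at most $7(1+x'_i)\le7\beta_c$. This proves
the claim.

Fix $T\in(0,1]$. Let $\Pi$ be the set of vertices that are in an
infinite cluster of $\omega(t)$ for every $t\in[0,T]$. By the claim and
Theorem \ref{second}, the probability that $\Pi$ misses $[-R,R]$ is at
least $cT$ for every $R$. Hence $\prob(\Pi=\emptyset)\ge cT$. This
event is invariant under translations of $\Z$, which act ergodically on
the independent trajectories of the edges. So $\Pi=\emptyset$ almost
surely.

For a vertex $v$, let $O_v$ be the set of times at which its cluster is
finite. By stationarity in time, almost surely every $O_v$ meets every
interval with rational endpoints. The edges at a vertex change state at
total expected rate $\sum_e2p_e(1-p_e)<\infty$. So almost surely they
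make finitely many changes in any bounded time interval, and a cluster
that is finite at time $t$ stays the same during some interval
$[t,t+\eta)$. It follows that the interior of $O_v$ is dense. Since
$\Exc=\bigcap_{v\in\Z}O_v$, the result follows from Baire's theorem.
\end{proof}

\subsection{Scope of the method}

We close with three comments on what the argument does and does not
give.

\begin{enumerate}
\item Exceptional times occur only at $\beta_c$, by the argument of
\cite{HPS}. If $\beta>\beta_c$ and $T$ is small, then the edges that
stay open throughout $[0,T]$ dominate the model at some
$\beta'>\beta_c$. If $\beta<\beta_c$ and $T$ is small, then the edges
that are open at some time in $[0,T]$ are dominated by the model at
some $\beta'<\beta_c$.

\item By Fubini's theorem $\Exc$ has Lebesgue measure zero, and by
Theorem \ref{main} it has packing dimension one. We have not determined
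its Hausdorff dimension. The heuristic in the introduction suggests
that it is zero, in contrast with the exceptional set in \cite{AH}.

\item Our proofs use the independence of the edges throughout, and so
they leave the following question open. Does the equality of Theorem
\ref{equal} also hold in the corresponding inequality of \cite{ACCN}
for the inverse square random cluster models with $q>1$, and in
particular for the Ising model?
\end{enumerate}

\end{document}
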